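\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Failure of Weyl's law on analytic domains]
{Failure of Weyl's law for non-selfadjoint \\ operators on analytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for strongly elliptic operators with constant complex coefficients on bounded domains in $\RR^d$, $d\ge2$.
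Weyl's law predicts that the eigenvalues are distributed in the complex plane like the values of the symbol.
We prove that this prediction is false on every domain with real-analytic boundary, for every symbol whose range has positive area.
At high energies, Weyl's law therefore holds on such a domain if and only if the principal symbol has constant argument.
For second order operators one suitably oriented analytic piece of boundary is enough, and we determine all convex polygons on which the law holds.
\end{abstract}

\maketitle

\section{Model and results}

This paper is about the eigenvalues of elliptic operators with constant complex coefficients on a bounded open set $\Omega\subset\RR^d$, $d\ge 2$.
Let $p$ be a complex polynomial of degree $2m\ge2$ on $\RR^d$. We assume that it is \textit{strongly elliptic}: its homogeneous part of degree $2m$ has positive real part on $\RR^d\setminus\{0\}$.
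With $D=-i\nabla$ and a small parameter $h>0$ we put
\[
P_h=p_h(hD)+V_h \quad\text{on } L^2(\Omega).
\]
Here $p_h$ is a polynomial of degree at most $2m$ whose coefficients tend to those of $p$ as $h\to0$.
The complex potentials $V_h$ are supported in a fixed compact subset of $\Omega$ and satisfy $\|V_h\|_\infty\to0$.
The main case is $p_h=p$, $V_h=0$.
We impose Dirichlet boundary conditions, so that $P_h$ is the sectorial operator with form domain $H^m_0(\Omega)$. Its resolvent is compact.

Let $\lambda_j(h)$ be the eigenvalues of $P_h$, repeated according to algebraic multiplicity. We compare two measures on $\CC$,
\[
\mu_h=(2\pi h)^d\sum_j\delta_{\lambda_j(h)}
\qquad\text{and}\qquad
\mu_W(\Gamma)=|\Omega|\,\big|\{\xi\in\RR^d : p(\xi)\in\Gamma\}\big| ,
\]
where $|\cdot|$ is Lebesgue measure. We say that \textit{Weyl's law} holds if
\begin{equation}
\label{e:weyl}
\lim_{h\to0}\int f\,d\mu_h=\int f\,d\mu_W\qquad\text{for all } f\in C_c(\CC).
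\end{equation}
This formulation covers two limits.
The operator $p(hD)$ on $\Omega$ is unitarily equivalent to $p(D)$ on the large set $h^{-1}\Omega$. In this \textit{large volume limit}, \eqref{e:weyl} says that Dirichlet and periodic boundary conditions give the same density of states.
For the \textit{high energy limit} one fixes an operator
\begin{equation}
\label{e:H}
H=r(D)+V ,
\end{equation}
where $r$ is strongly elliptic of degree $2m$ and $V$ is bounded with compact support in $\Omega$, and takes $P_h=h^{2m}H$.
Then $p$ is the principal symbol of $H$, and \eqref{e:weyl} gives the asymptotic number of large eigenvalues of $H$ in sectors.

A constant coefficient operator is normal on $\RR^d$ and on every flat torus, and on a torus \eqref{e:weyl} is a count of lattice points.
The problem is to decide whether a boundary can change the leading term.
We answer this for all analytic boundaries. We call $\Omega$ an \textit{analytic domain} if $\partial\Omega$ is a real-analytic hypersurface and $\Omega$ lies locally on one side of it.

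\begin{thm}
\label{t:main}
Let $\Omega$ be a bounded analytic domain and assume that $p(\RR^d)\subset\CC$ has positive area.
Let $c\in\RR$ satisfy $\re p+c>0$ on $\RR^d$, and let $k$ be an integer with $2km>d$. Then
\begin{equation}
\label{e:deficit}
\limsup_{h\to0}\ (2\pi h)^d\sum_j|\lambda_j(h)+c|^{-2k}
\ <\ |\Omega|\int_{\RR^d}|p(\xi)+c|^{-2k}\,d\xi .
\end{equation}
In particular, Weyl's law \eqref{e:weyl} does not hold along any sequence $h\to0$.
\end{thm}

The last assertion follows from \eqref{e:deficit} by approximating $|z+c|^{-2k}$ from below by functions in $C_c(\CC)$.

The area condition holds as soon as $\nabla\re p$ and $\nabla\im p$ are linearly independent at one point. Thus it excludes only a proper real-algebraic subset of the symbols of a given degree.
If $p$ is homogeneous, its range is a sector, and the condition says that $\arg p$ is not constant on $\RR^d\setminus\{0\}$.
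The simplest example is $-\partial_1^2-a\,\partial_2^2$ in the plane, with $\re a>0$ and $a\notin\RR$.
In the high energy limit we obtain a complete classification.

\begin{cor}
\label{c:high}
Let $H$ be an operator of the form \eqref{e:H} on a bounded analytic domain.
Then $H$ obeys Weyl's law if and only if its principal symbol has constant argument.
If the argument is not constant, $H$ is not similar to a normal operator, and so $L^2(\Omega)$ has no Riesz basis of eigenfunctions of $H$.
\end{cor}

For second order operators the obstruction is local, and the rest of the boundary may be arbitrary.
Let $A$ be a complex symmetric matrix with positive definite real part. We call a unit vector $\nu\in\RR^d$ a \textit{principal direction} if $A\nu$ is a complex multiple of a real vector.

\begin{thm}
\label{t:local}
Let $p(\xi)=\xi\cdot A\xi$ and let $\Omega$ be any bounded open set.
\begin{enumerate}[(a)]
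\item Suppose that near some boundary point, in suitable Euclidean coordinates, $\Omega$ is the region below the graph of a real-analytic function, and that the normal at this point is not a principal direction. Then \eqref{e:deficit} holds for all $c>0$ and all integers $k>d/2$.
\item Let $d=2$ and let $A$ not be a complex multiple of a real matrix. Then $p(D)$ obeys Weyl's law on a convex polygon if and only if the polygon is a parallelogram whose normals are principal directions.
\end{enumerate}
\end{thm}

We now compare these statements with earlier work.
If the principal symbol has constant argument, a multiple of $H$ is a lower order perturbation of a selfadjoint operator. Weyl's law is then classical, see \cite{Agmon-65,Agranovich-97}.
For operators far from selfadjoint ones, Agranovich and Markus \cite{AgranovichM-89} estimate the eigenvalue counting function by comparison with the singular values. Their bounds do not give an asymptotic formula.

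Counterexamples to Weyl's law are known for variable coefficients. Seeley \cite{Seeley-86} found elliptic operators on a torus with empty spectrum, and the eigenvalues of the complex harmonic oscillator lie on a ray although its symbol fills a sector \cite{Davies-99}.
Melin and Sj\"ostrand \cite{MelinS-02} bound determinants of operators with analytic symbols by deforming phase space into the complex domain, and they compute the variation of the bound.
This is the work closest to ours in method. It concerns operators without boundary, and the first variation found there vanishes if the symbol does not depend on $x$.
With constant coefficients, a drift as in $p(\xi)=|\xi|^2+i\xi_1$ destroys Weyl's law in the large volume limit, because an exponential weight removes the drift \cite{ReddyT-94}.
That mechanism is absent for even symbols, and principal symbols are always even.
In the opposite direction, small random potentials restore Weyl's law for large classes of operators on $\RR^d$ and on closed manifolds \cite{Hager-06,Sjoestrand-09,BordeauxS-10}.
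By Theorem \ref{t:main}, no small potential supported at a fixed distance from the boundary can do this on an analytic domain.
We are not aware of an earlier result which decides \eqref{e:weyl} on general analytic domains, even for $-\partial_1^2-a\,\partial_2^2$.

The same problem appears in the physics of the non-Hermitian skin effect.
Zhang, Yang and Fang \cite{ZhangYF-22} single out positive area of the range of the symbol as the criterion for this effect, and they observe that it disappears at edges which respect a mirror symmetry. Our two hypotheses correspond to these observations.
Wang, Song and Wang \cite{WangSW-24} propose that lattice operators have one universal density of states on all generic shapes, given by their amoeba formula. For even symbols that formula reduces to the density for periodic boundary conditions.
Theorem \ref{t:main} shows that the continuum analogue of this proposal is false on every analytic shape.
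It says nothing about lattice operators or about boundaries which are merely smooth, and it does not identify the limit points of $\mu_h$.

Let us explain where analyticity enters.
By Schur's inequality the sum in \eqref{e:deficit} is at most the squared Hilbert--Schmidt norm of any operator similar to $(P_h+c)^{-k}$.
For $(P_h+c)^{-k}$ itself this norm can be computed from the translation invariant operator, and it gives the right side of \eqref{e:deficit}.
We lower the norm by a similarity, as one does for matrices \cite{Mirsky-58}.
Our similarity is $\exp(t\Theta/h)$, where $\Theta$ shifts a function along the boundary by a distance of order $h$ and multiplies it by a phase.
Its norm may be exponentially large in $1/h$, but the conjugated operator stays bounded if the boundary is analytic.
This is a variant of the analytic distortions of \cite{AguilarC-71,Hunziker-86}.
The first variation of the Hilbert--Schmidt norm is a boundary integral, and it vanishes for all choices of $\Theta$ only if $p(\RR^d)$ has zero area.

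\section{Proof of Theorem \ref{t:main}}

\begin{rem}[Norms and conventions]
\label{r:norms}
We add $c$ to $p$, $p_h$ and $P_h$ and keep the same letters, so that $\re p(\xi)\ge\kappa\la\xi\ra^{2m}$ for some $\kappa>0$, where $\la\xi\ra=(1+|\xi|^2)^{1/2}$.
We write $P=P_h$. Throughout, $h$ is small and constants $C$ do not depend on $h$.
Scalar products are linear in the first argument, and $\|\cdot\|_s$ is the Schatten norm of index $s$.

Let $\cH$ be the space $H^m_0(\Omega)$ with the norm given by $\|u\|_\cH^2=\sum_{|\alpha|\le m}\|(hD)^\alpha u\|^2$. Its elements are extended by zero to $\RR^d$.
Let $\cH^*$ be its antidual, so that $\cH\subset L^2(\Omega)\subset\cH^*$.
Integration by parts shows that an operator $\sum_{|\alpha|\le 2m}a_\alpha(x)(hD)^\alpha$ maps $\cH$ to $\cH^*$ with norm at most $C\max_\alpha\|a_\alpha\|_{C^m}$.
By Plancherel's theorem $\re\la Pu,u\ra\ge C^{-1}\|u\|_\cH^2$. Hence $R=P^{-1}$ and its adjoint $R^*$ map $\cH^*$ to $\cH$ with norm at most $C$.
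We regard $K=R^k$ as an operator on $L^2(\Omega)$.

Put $e_\xi(x)=e^{ix\cdot\xi/h}$. For fixed $\xi\in\RR^d$ and $a\in C_c^\infty(\Omega)$ we have $P(ae_\xi)=p(\xi)ae_\xi+o(1)$ in $L^2$ as $h\to0$, and similarly for the adjoint. Applying $R$, respectively $R^*$, we get
\begin{equation}
\label{e:planewave}
R(ae_\xi)=p(\xi)^{-1}ae_\xi+o(1),\qquad
R^*(ae_\xi)=\overline{p(\xi)}^{\,-1}ae_\xi+o(1)\qquad\text{in }\cH .
\end{equation}
\end{rem}

Besides H\"older's inequality for Schatten norms we use three standard facts. They can be found in Chapters 1, 4 and 9 of \cite{Simon-05}.

\begin{prp}[\cite{Simon-05}]
\label{p:known}
\
\begin{enumerate}[(a)]
\item The eigenvalues $z_j$ of a Hilbert--Schmidt operator $T$, counted with algebraic multiplicity, satisfy $\sum_j|z_j|^2\le\|T\|_2^2$. Equality holds if $T$ is normal.
\item For $2\le s<\infty$ the operators $f(x)b(hD)$ and $b(hD)f(x)$ on $L^2(\RR^d)$ have Schatten norm of index $s$ at most $(2\pi h)^{-d/s}\|f\|_{L^s}\|b\|_{L^s}$.
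\item For integer $n\ge1$ the regularised determinant $T\mapsto\det_n(1-T)$ is holomorphic on the Schatten class of index $n$. The zeros of $z\mapsto\det_n(1-zT)$ are the reciprocals of the non-zero eigenvalues of $T$, with algebraic multiplicity.
\end{enumerate}
\end{prp}

Let $q\colon\Omega\times\RR^d\to\CC$ be smooth with $|q(x,\xi)|\le C\la\xi\ra^{2m}$.
A \textit{deformation of $P$ with symbol $q$} is a family of operators $P(t)\colon\cH\to\cH^*$, defined for small $h$ and for $t$ in a disc $\{|t|<t_0\}\subset\CC$ independent of $h$, with the following properties.
\begin{enumerate}
\item[(D1)] $P(t)$ is holomorphic in $t$, $P(0)=P$, and $\|P(t)\|_{\cH\to\cH^*}\le C$.
\item[(D2)] The operators $R(t)=P(t)^{-1}$ and $R$ on $L^2(\Omega)$ have the same non-zero eigenvalues with the same algebraic multiplicities.
\item[(D3)] $P'(0)(ae_\xi)=q(\cdot,\xi)\,ae_\xi+o(1)$ in $L^2$, for all $\xi\in\RR^d$ and $a\in C_c^\infty(\Omega)$.
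\end{enumerate}
By (D1) and Cauchy's estimate, $\|P(t)-P\|\le C|t|$ for $|t|<t_0/2$. So, after $t_0$ is decreased, $R(t)\colon\cH^*\to\cH$ exists, is holomorphic, and has norm at most $C$. We always assume that this has been done.

The theorem splits into the following two statements.

\begin{prp}
\label{p:main1}
Let $\Omega$ be a bounded open set. If $P$ has a deformation whose symbol $q$ satisfies
\begin{equation}
\label{e:I}
I(q):=\int_\Omega\int_{\RR^d}\frac{q(x,\xi)}{p(\xi)}\,|p(\xi)|^{-2k}\,d\xi\,dx\neq0,
\end{equation}
then \eqref{e:deficit} holds.
\end{prp}

\begin{prp}
\label{p:main2}
Let $\Omega$ be a bounded analytic domain with outer unit normal $\nu$, and let $y,\zeta\in\RR^d$.
There are a vector field $X\in C_c^\infty(\RR^d;\RR^d)$ and a function $\psi\in C_c^\infty(\RR^d;\RR)$ with
\[
X(x)=y-(y\cdot\nu(x))\,\nu(x),\qquad\psi(x)=\zeta\cdot x\qquad\text{for } x\in\partial\Omega,
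\]
such that $P$ has a deformation with symbol
\[
q(x,\xi)=i\,\nabla_xG(x,\xi)\cdot\nabla p(\xi),\qquad G(x,\xi)=e^{i(X(x)\cdot\xi+\psi(x))}.
\]
\end{prp}

We prove the propositions in turn and then choose $y$ and $\zeta$. The first proof needs two lemmas, which hold for every bounded open set.
Let $\Pi_M$ be the Fourier multiplier $1_{\{|\xi|>M\}}(hD)$.

\begin{lem}
\label{l:schatten}
Let $T\colon L^2(\Omega)\to\cH$ have norm at most one. For $f\in L^\infty(\Omega)$ and $M\ge1$,
\[
\|fT\|_{2k}\le Ch^{-d/2k}\|f\|_{L^{2k}(\Omega)},\qquad
\|\Pi_MT\|_{2k}\le Ch^{-d/2k}M^{-m+d/2k},
\]
where both operators are considered with values in $L^2$.
\end{lem}

\begin{proof}
For $|\alpha|\le m$ put $b_\alpha(\xi)=\xi^\alpha\big/\sum_{|\beta|\le m}\xi^{2\beta}$. Then $|b_\alpha|\le C\la\xi\ra^{-m}$, and this function lies in $L^{2k}$ because $2km>d$.
The derivatives of order at most $m$ of a function in $\cH$ vanish almost everywhere outside $\Omega$. Hence
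\[
T=\sum_{|\alpha|\le m}b_\alpha(hD)\,1_\Omega\,(hD)^\alpha T .
\]
The operators $(hD)^\alpha T$ have norm at most one on $L^2$. Now apply Proposition \ref{p:known}\,(b) to $f\,b_\alpha(hD)$ and to $\Pi_Mb_\alpha(hD)1_\Omega$.
\end{proof}

Taking $f=1$ and using H\"older's inequality we obtain $\|K\|_2\le Ch^{-d/2}$.

\begin{lem}
\label{l:trace}
Let $T=T_h$ be operators on $L^2(\Omega)$ with $\|T\|\le C$ and $\|T\|_2\le Ch^{-d/2}$.
Assume that there is a bounded measurable function $\tau$ such that
\[
\lim_{h\to0}\la T(ae_\xi),ae_\xi\ra=\int_\Omega\tau(x,\xi)\,|a(x)|^2\,dx
\qquad\text{for all }\xi\in\RR^d,\ a\in C_c^\infty(\Omega).
\]
Then
\[
\lim_{h\to0}\,(2\pi h)^d\Tr(K^*T)=\int_\Omega\int_{\RR^d}\tau(x,\xi)\,\overline{p(\xi)}^{\,-k}\,d\xi\,dx .
\]
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$. We split
\[
\Tr(K^*T)=\Tr\big((K\chi)^*T\chi\big)+\Tr\big((1-\chi^2)K^*T\big).
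\]
By Lemma \ref{l:schatten} the second term is bounded in modulus by
\begin{equation}
\label{e:layer}
\|(1-\chi^2)R^*\|_{2k}\,\|R^*\|_{2k}^{k-1}\,\|T\|_2\le Ch^{-d}\,\|1-\chi^2\|_{L^{2k}(\Omega)},
\end{equation}
with $C$ independent of $\chi$. Plancherel's theorem for the integral kernels gives
\begin{equation}
\label{e:plancherel}
(2\pi h)^d\Tr\big((K\chi)^*T\chi\big)=\int_{\RR^d}\la T(\chi e_\xi),K(\chi e_\xi)\ra\,d\xi .
\end{equation}
The region $|\xi|>M$ contributes at most
\[
(2\pi h)^d\,\|T\|_2\,\|K\chi\Pi_M\|_2
\le(2\pi h)^d\,\|T\|_2\,\|\Pi_M\chi R^*\|_{2k}\,\|R^*\|_{2k}^{k-1}
\le C_\chi M^{-m+d/2k}.
\]
The integrand in \eqref{e:plancherel} is bounded uniformly in $h$ and $\xi$. By \eqref{e:planewave} it converges for each $\xi$ to $\overline{p(\xi)}^{\,-k}\int_\Omega\tau(x,\xi)\chi(x)^2\,dx$.
So dominated convergence applies on $\{|\xi|\le M\}$.
We let first $h\to0$, then $M\to\infty$, and finally $\chi\uparrow1_\Omega$, using \eqref{e:layer} in the last step.
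\end{proof}

The choice $T=K$ yields
\begin{equation}
\label{e:HS}
\lim_{h\to0}\,(2\pi h)^d\|K\|_2^2=W:=|\Omega|\int_{\RR^d}|p(\xi)|^{-2k}\,d\xi ,
\end{equation}
which is the right side of \eqref{e:deficit}.

\begin{proof}[Proof of Proposition \ref{p:main1}]
Put $K(t)=R(t)^k$. By Lemma \ref{l:schatten}, $R(t)$ is holomorphic with values in the Schatten class of index $2k$, with norm at most $Ch^{-d/2k}$.
Hence $K(t)$ is a holomorphic family of Hilbert--Schmidt operators with $\|K(t)\|\le C$ and $\|K(t)\|_2\le Ch^{-d/2}$.
By Cauchy's estimates $K'(0)$ obeys bounds of the same form, and for $|t|<t_0/2$
\begin{equation}
\label{e:taylor}
\|K(t)\|_2^2\le\|K\|_2^2+2\re\big(t\Tr(K^*K'(0))\big)+C|t|^2h^{-d}.
\end{equation}
We have
\[
K'(0)=-\sum_{j=1}^kR^{j}\,P'(0)\,R^{k+1-j}.
\]
We apply this to $ae_\xi$, one factor at a time, using \eqref{e:planewave} and (D3).
This is legitimate because $P'(0)\colon\cH\to\cH^*$ is uniformly bounded and $q(\cdot,\xi)a\in C_c^\infty(\Omega)$. The result is
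\[
K'(0)(ae_\xi)=-k\,q(\cdot,\xi)\,p(\xi)^{-k-1}\,ae_\xi+o(1)\qquad\text{in } L^2 .
\]
Lemma \ref{l:trace} now gives $(2\pi h)^d\Tr(K^*K'(0))\to-kI(q)$.
By (D2) and Proposition \ref{p:known}\,(a) we have $\sum_j|\lambda_j(h)|^{-2k}\le\|K(t)\|_2^2$. Together with \eqref{e:HS} and \eqref{e:taylor} this shows
\[
\limsup_{h\to0}\,(2\pi h)^d\sum_j|\lambda_j(h)|^{-2k}\le W-2k\re\big(tI(q)\big)+C|t|^2 .
\]
For $t=\varepsilon\,\overline{I(q)}$ with small $\varepsilon>0$ the right side is less than $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main2}]
We first construct a flow which is analytic in time.
Let $\rho$ be the signed distance to $\partial\Omega$, negative in $\Omega$.
Choose $\delta>0$ so small that on the collar $U=\{|\rho|<2\delta\}$ the function $\rho$ is real-analytic and all $V_h$ vanish.
Since $|\nabla\rho|=1$, the analytic vector field $Y=y-(y\cdot\nabla\rho)\nabla\rho$ is tangent to the compact level sets of $\rho$ in $U$.
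So its flow $\Psi(s,x)$ exists for all $s\in\RR$ and preserves $\rho$. It is real-analytic, and therefore extends holomorphically to a complex neighbourhood of $\{0\}\times\{|\rho|\le\delta\}$.

Let $\beta\colon\RR^d\to[0,1]$ be a smooth function of $\rho$ which equals one near $\partial\Omega$ and is supported in $\{|\rho|<\delta\}$. Put $X=\beta Y$ and $\psi(x)=\beta(x)\,\zeta\cdot x$.
As $\beta$ is constant along the orbits of $Y$, the flow of $X$ is
\[
\phi_s(x)=\Psi(s\beta(x),x)\quad\text{for } x\in U,\qquad \phi_s(x)=x\quad\text{for } x\notin U .
\]
It maps $\Omega$ onto itself. Define
\[
\sigma_s(x)=\int_0^s\psi(\phi_v(x))\,dv=\beta(x)\int_0^s\zeta\cdot\phi_v(x)\,dv,
\]
and let $M_s(x)$ be the inverse transpose of the Jacobi matrix of $\phi_s$.
The explicit formulas show that there is $s_0>0$ such that $\phi_s$, $\sigma_s$ and $M_s$ extend holomorphically to $|s|<3s_0$, with each of their $x$-derivatives bounded on $\Omega$ uniformly in $s$.

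For real $s$ put $E_su=e^{i\sigma_s/h}\,u\circ\phi_s$.
Since $\sigma_{s+v}=\sigma_s+\sigma_v\circ\phi_s$, the operators $E_s$ form a group. They commute with $V_h$, and by the chain rule $E_s\,hD\,E_s^{-1}=M_s(hD-\nabla\sigma_s)$. Thus
\begin{equation}
\label{e:B}
B(s):=E_sPE_s^{-1}=p_h\big(M_s(hD-\nabla\sigma_s)\big)+V_h .
\end{equation}
We fix an order of the factors in each monomial and use the right side to define $B(s)$ for complex $s$.
By Remark \ref{r:norms}, $B(s)\colon\cH\to\cH^*$ is holomorphic in $|s|<3s_0$ and bounded uniformly in $h$.

Now let $\Theta=E_h$. We have $\sigma_h/h=\psi+O(h)$ with all derivatives. Hence $\Theta$ and its $L^2$-adjoint are uniformly bounded on $L^2$ and on $\cH$.
So $\Theta$ has norm at most some constant $C_0$ on each of the spaces $\cH$, $L^2(\Omega)$ and $\cH^*$. Define
\begin{equation}
\label{e:series}
P(t)=e^{t\Theta/h}\,P\,e^{-t\Theta/h}=\sum_{n=0}^\infty\frac{t^n}{n!}\,Q_n,
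\qquad Q_0=P,\quad Q_{n+1}=\frac1h\,[\Theta,Q_n].
\end{equation}
Then $R(t)$ is similar to $R$ on $L^2(\Omega)$, which gives (D2).

To prove (D1) we estimate the norm of $Q_n\colon\cH\to\cH^*$.
The group property gives $\Theta B(s)=B(s+h)\Theta$ for real $s$.
With the difference quotient $\delta_hB(s)=(B(s+h)-B(s))/h$ it follows by induction that
\[
Q_n=(\delta_h^nB)(0)\,\Theta^n .
\]
If $nh\le s_0$, we write
\[
(\delta_h^nB)(0)=\int_{[0,1]^n}B^{(n)}\big(h(v_1+\dots+v_n)\big)\,dv
\]
and use Cauchy's estimate on discs of radius $s_0$. This gives $\|Q_n\|\le C\,n!\,(C_0/s_0)^n$.
If $nh>s_0$, the recursion in \eqref{e:series} and the inequality $n^n\le e^nn!$ give
\[
\|Q_n\|\le C\,(2C_0/h)^n\le C\,(2C_0n/s_0)^n\le C\,n!\,(2eC_0/s_0)^n .
\]
So the series \eqref{e:series} is bounded uniformly in $h$ for $|t|<s_0/(4eC_0)$, and (D1) holds.

It remains to compute the symbol of $P'(0)=(\delta_hB)(0)\,\Theta$. For fixed $a$ and $\xi$ we have $\Theta(ae_\xi)=a_he_\xi$, where
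\[
a_h(x)=e^{i\sigma_h(x)/h}\,e^{i\xi\cdot(\phi_h(x)-x)/h}\,a(\phi_h(x))
\]
converges to $G(\cdot,\xi)a$ in $C_c^\infty(\Omega)$.
Write $B(s)=\sum_\alpha a_\alpha(s,x;h)(hD)^\alpha+V_h$.
By \eqref{e:B}, the coefficients of the polynomial $\sum_\alpha a_\alpha\xi^\alpha$ converge to those of $p(M_s(\xi-\nabla\sigma_s))$, uniformly in $x\in\Omega$ and $|s|<3s_0$.
They are holomorphic in $s$, so the coefficients of $(\delta_hB)(0)$ converge uniformly to those of
\[
\frac{d}{ds}\Big|_{s=0}p\big(M_s(\xi-\nabla\sigma_s)\big)=-\nabla_x(X\cdot\xi+\psi)\cdot\nabla p(\xi).
\]
Hence (D3) holds with $q=-G\,\nabla_x(X\cdot\xi+\psi)\cdot\nabla p=i\nabla_xG\cdot\nabla p$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t:main}]
Consider the complex vector field
\begin{equation}
\label{e:J}
J(\xi)=|p(\xi)|^{-2k}\,\frac{\nabla p(\xi)}{p(\xi)},\qquad
\hat J(y)=\int_{\RR^d}e^{iy\cdot\xi}J(\xi)\,d\xi .
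\end{equation}
The functions $\la\xi\ra J$ and $\partial_jJ$ are integrable, and
\[
\partial_jJ_l-\partial_lJ_j=-2ik\,|p|^{-2k-2}\,\im\big(\overline{\partial_jp}\;\partial_lp\big).
\]
If all these expressions vanished identically, the real differential of $p\colon\RR^d\to\CC$ would have rank at most one everywhere. By Sard's theorem $p(\RR^d)$ would then have zero area.
Therefore $y_j\hat J_l(y)\ne y_l\hat J_j(y)$ for some $j,l$ and some $y\in\RR^d$.
For this $y$ the vector $\hat J(y)$ is not a complex multiple of $y$. So there is a real unit vector $\nu_0\perp y$ with $\nu_0\cdot\hat J(y)\ne0$.

We apply Proposition \ref{p:main2} with this $y$. By the divergence theorem in the variable $x$,
\[
I(q)=i\int_{\RR^d}\int_\Omega\nabla_xG(x,\xi)\cdot J(\xi)\,dx\,d\xi
=i\int_{\partial\Omega}e^{i\zeta\cdot x}\,w(x)\,dS(x),
\qquad w(x)=\nu(x)\cdot\hat J(X(x)).
\]
The function $w$ is continuous and does not depend on $\zeta$.
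Let $x_0$ maximise $\nu_0\cdot x$ on $\overline\Omega$. Then $\nu(x_0)=\nu_0$ and $X(x_0)=y$, so $w(x_0)\ne0$.
Thus $w\,dS$ is a non-zero complex measure on $\RR^d$, and its Fourier transform is non-zero at some $\zeta$.
For this $\zeta$ we have $I(q)\neq0$, and Proposition \ref{p:main1} gives \eqref{e:deficit}.
\end{proof}

\section{Proofs of Corollary \ref{c:high} and Theorem \ref{t:local}}

We keep the conventions of Remark \ref{r:norms}.

\begin{proof}[Proof of Corollary \ref{c:high}]
Suppose that the principal symbol has constant argument. After multiplication by a constant it is positive.
For the Dirichlet problem of such an operator on a smooth bounded domain, with bounded lower order coefficients, all but finitely many eigenvalues lie in any given open sector around the positive axis, and their counting function has the Weyl asymptotics \cite{Agmon-65,Agranovich-97}. This is \eqref{e:weyl}.
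If the argument is not constant, Theorem \ref{t:main} applies.

Assume in the second case that $H$ is similar to a normal operator.
By polar decomposition we may take the similarity to be $e^Z$ with $Z$ bounded, selfadjoint and independent of $h$. Put
\[
f(t)=\|e^{-tZ}Ke^{tZ}\|_2^2,\qquad t\in\RR .
\]
The map $T\mapsto[T,Z]$ is selfadjoint on the Hilbert--Schmidt class, so $f$ is convex. Since $e^{-Z}Ke^Z$ is normal,
\[
\sum_j|\lambda_j(h)|^{-2k}=f(1)\ge f(0)+f'(0)=\|K\|_2^2+2\re\Tr\big(K^*[K,Z]\big).
\]
For $u=ae_\xi$, \eqref{e:planewave} gives $\la[K,Z]u,u\ra=\la Zu,K^*u\ra-\la ZKu,u\ra\to0$.
By Lemma \ref{l:trace} with $\tau=0$, the last trace is $o(h^{-d})$. In view of \eqref{e:HS} this contradicts \eqref{e:deficit}.
\end{proof}

In the setting of Theorem \ref{t:local} our convention means $p(\xi)=\xi\cdot A\xi+c$.
We diagonalise $\re A$ and $\im A$ simultaneously and rescale. This gives a real invertible matrix $L$ with
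\begin{equation}
\label{e:diag}
L^TAL=\diag(e^{i\theta_1},\dots,e^{i\theta_d}),\qquad|\theta_j|<\pi/2 .
\end{equation}
A real unit vector $\nu$ is a principal direction if and only if $\theta_j$ takes the same value for all $j$ with $(L^{-1}\nu)_j\ne0$.
Let $S$ be the matrix with entries $S_{jl}=\int\xi_jJ_l(\xi)\,d\xi$, where $J$ is given by \eqref{e:J}.

\begin{lem}
\label{l:S}
Every real unit eigenvector of $S$ is a principal direction.
\end{lem}

\begin{proof}
We substitute $\xi=L\eta$ and put $p_\theta(\eta)=c+\sum_je^{i\theta_j}\eta_j^2$. This function is even in each variable, so
\[
S=|\det L|\;L\diag(s_1,\dots,s_d)L^{-1},\qquad
s_j=2\int_{\RR^d}|p_\theta|^{-2k}\,\frac{e^{i\theta_j}\eta_j^2}{p_\theta}\,d\eta .
\]
It suffices to show that $\theta_j\neq\theta_l$ implies $s_j\ne s_l$.
The function $F(\theta)=\int|p_\theta|^{-2k}d\eta$ on the cube $(-\pi/2,\pi/2)^d$ is symmetric in its arguments and satisfies $\partial_jF=k\im s_j$.
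For $z\in\CC^d$ with $\im z$ in this cube let
\[
u_z(\eta)=e^{(z_1+\dots+z_d)/4}\Big(c+\sum_ne^{z_n}\eta_n^2\Big)^{-k}.
\]
This is a holomorphic function of $z$ with values in $L^2(\RR^d)$, and rescaling $\eta$ shows that $\|u_z\|^2=F(\im z)$. Therefore
\[
(\partial_j-\partial_l)^2F(\im z)=4\,\big\|(\partial_{z_j}-\partial_{z_l})u_z\big\|^2>0\qquad\text{for } j\ne l .
\]
Let $\theta_j\ne\theta_l$, and join $\theta$ by a segment to the point obtained by exchanging these two coordinates.
On this segment $F$ is strictly convex, and it has equal values at the end points.
Hence its derivative at the end point $\theta$ is not zero, that is, $\im s_j\ne\im s_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
(a) Let $x_0$ be the given boundary point. Choose a ball $U$ around $x_0$ on which all $V_h$ vanish and in which $\Omega$ is given by $x_d<g(x')$, with $g$ real-analytic and $x=(x',x_d)$.
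By Lemma \ref{l:S} the vector $S\nu(x_0)$ is not a complex multiple of $\nu(x_0)$.
So there is $b\in\RR^{d-1}$ such that the tangent field $Y(x)=(b,\,b\cdot\nabla g(x'))$ satisfies $Y(x_0)\cdot S\nu(x_0)\ne0$.
For a non-negative $\beta\in C_c^\infty(U)$ with $\beta(x_0)=1$ put
\[
\phi_t(x)=\big(x'+t\beta(x)b,\ x_d+g(x'+t\beta(x)b)-g(x')\big)\quad\text{for } x\in U,
\]
and $\phi_t(x)=x$ elsewhere. This map and its $x$-derivatives are holomorphic in $t$ near zero.
For small real $t$ it is a diffeomorphism which preserves $U$ and the function $x_d-g(x')$ on $U$. Hence it maps $\Omega$ onto itself.

Let $M_t$ be the inverse transpose of its Jacobi matrix and put $P(t)=p_h(M_t\,hD)+V_h$.
As for \eqref{e:B}, this family satisfies (D1), and it satisfies (D3) with $q=-\nabla_x(\beta Y\cdot\xi)\cdot\nabla p$.
For real $t$ it is conjugate to $P$ by the map $u\mapsto u\circ\phi_t$.
So for each $z$ the holomorphic function $t\mapsto\det_{2k}(1-zR(t))$ is constant on a real interval, and therefore constant. By Proposition \ref{p:known}\,(c) this gives (D2).
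The divergence theorem yields
\[
I(q)=-\int_{\partial\Omega\cap U}\beta(x)\,Y(x)\cdot S\nu(x)\,dS(x).
\]
This is not zero if the support of $\beta$ is small enough, and Proposition \ref{p:main1} applies.

(b) Here $\theta_1\ne\theta_2$ in \eqref{e:diag}, so the principal directions are those of the two columns of $L$.
If the normal of some side is not principal, Weyl's law fails by (a).
Otherwise the convex polygon is a parallelogram with principal normals. In the coordinates $\tilde x=L^Tx$ it is a rectangle with sides parallel to the axes, of lengths $l_1,l_2$ say, and the operator is $e^{i\theta_1}\tilde D_1^2+e^{i\theta_2}\tilde D_2^2+c$.
Products of sines form an orthogonal basis of eigenfunctions. Thus the eigenvalues of $p(hD)$ are
\[
p_\theta(\pi hn_1/l_1,\ \pi hn_2/l_2),\qquad n_1,n_2\in\{1,2,\dots\}.
\]
Since $l_1l_2=|\det L|\,|\Omega|$, \eqref{e:weyl} follows from the convergence of Riemann sums.
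\end{proof}

\begin{rem}
On the unit disc the failure of Weyl's law can be seen explicitly.
For $|\tau|<1$ the operator $H_\tau=-\Delta-\tau(\partial_1+i\partial_2)^2$ is strongly elliptic, and its symbol fills the sector $|\arg z|\le\arcsin|\tau|$.
Rotations of the disc conjugate $H_\tau$ to $H_{\omega\tau}$ for every $\omega$ with $|\omega|=1$.
The holomorphic function $\tau\mapsto\det_4(1-zH_\tau^{-1})$ is therefore constant on circles, and hence constant.
So $H_\tau$ has exactly the eigenvalues of the Dirichlet Laplacian, and all of them are real.
\end{rem}

\end{document}
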